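\documentclass[11pt]{amsart}
\allowdisplaybreaks
\usepackage[textwidth=420pt,marginratio=1:1]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand\C{\mathbb C}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\KK{\mathbb K}
\newcommand\PP{\mathbb P}
\newcommand\EE{\mathbb E}
\newcommand\cA{\mathcal A}
\newcommand\cE{\mathcal E}
\newcommand\cF{\mathcal F}
\newcommand\cI{\mathcal I}
\newcommand\cO{\mathcal O}
\newcommand\cR{\mathcal R}
\newcommand\cZ{\mathcal Z}
\newcommand\sfZ{\mathsf Z}
\newcommand\sfG{\mathsf G}
\newcommand\sx{\mathsf x}
\newcommand\sy{\mathsf y}
\newcommand\sh{\mathsf h}
\newcommand\bfa{{\boldsymbol a}}
\newcommand\bfn{{\boldsymbol n}}
\newcommand\SU{\mathrm{SU}}
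\newcommand\SW{\mathrm{SW}}
\newcommand\vir{\mathrm{vir}}
\newcommand\vd{\mathrm{vd}}
\newcommand\tY{\widetilde Y}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator*{\Res}{Res}

\begin{document}

\title[Vertical Vafa-Witten invariants with insertions]{Vertical Vafa-Witten invariants with insertions and Ramanujan's continued fractions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the vertical contribution to the refined $\SU(r)$ Vafa-Witten partition function of a surface with $p_g>0$, with arbitrary descendents of cohomology classes of positive degree inserted.

We prove a closed formula for this series in every rank. It is written in terms of theta functions and the nodes of a spectral curve of geometric genus one.

We deduce a Verlinde formula for the vertical component in every rank. We also prove the conjectures of G\"ottsche-Kool-Laarakker which express the vertical contributions in ranks $4$ and $5$ through Ramanujan's octic continued fraction and the Rogers-Ramanujan continued fraction.
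\end{abstract}
\maketitle

\section{Introduction}

The partition functions which Vafa-Witten \cite{VW} used to test $S$-duality were defined for projective surfaces by Tanaka-Thomas \cite{TT}, and lifted to K-theory by Thomas \cite{Tho}. We compute their vertical part in the presence of tautological classes.

Let $(S,H)$ be a smooth polarized surface with $H_1(S,\Z)=0$ and $p_g(S)>0$. Write $K=K_S$ and $\chi=\chi(\cO_S)$. Fix $r\geq2$ and an algebraic class $c_1$ for which semistable Higgs pairs are stable. The moduli space $N=N_S^H(r,c_1,c_2)$ of stable trace-free Higgs pairs has a symmetric obstruction theory, and $\C^*$ acts by scaling the Higgs field. We denote the primitive character by $y=e^m$, and treat $m$ as a complex number such that $y$ is not a root of unity. The \emph{vertical component} $N_{(1^r)}\subset N^{\C^*}$ is the locus where the universal sheaf splits into rank one eigensheaves, $\EE=\bigoplus_{j=0}^{r-1}\EE_j\otimes y^{-j}$.

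Let $\pi$ denote projection along $S$. For $\gamma\in H^*(S,\C)$ and an entire function $\varphi(\xi)=\sum_k\varphi_k\xi^k/k!$, we have the equivariant descendent
\[
\tau(\gamma\varphi):=\sum_k\varphi_k\,\pi_*\big(\gamma\cdot\ch_k(\EE\otimes\det(\EE)^{-1/r})\big).
\]
An \emph{insertion} is a finite sum $f=\sum_b\gamma_bf_b$, where each $f_b$ is entire and each $\gamma_b$ lies in $H^2(S,\C)$ or $H^4(S,\C)$. We extend $\tau$ linearly and define
\[
\sfZ(f):=q^{-\frac{\chi}{2r}+\frac{rK^2}{24}}\sum_{c_2}(-1)^{\vd}q^{\frac{\vd}{2r}}\int_{[N_{(1^r)}]^{\vir}}e^{\tau(f)}\,\frac{\ch (K_N^{\vir})^{\frac12}}{\ch\Lambda_{-1}(\nu^{\vir})^\vee}\,\td\big(T^{\vir}_{N_{(1^r)}}\big).
\]
Here $\vd=2rc_2-(r-1)c_1^2-(r^2-1)\chi$, and $\nu^{\vir}$ is the virtual normal bundle. These series encode the integrals of all polynomials in the descendents of classes of positive degree, in particular all $\SU(r)$ Donaldson observables.

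\subsection{Vertical contribution}
The series $\sfZ(0)$ is the vertical contribution to the refined Vafa-Witten partition function. Put $\delta_{a,b}=1$ if $a\equiv b$ modulo $r$, and $\delta_{a,b}=0$ otherwise.

\begin{theorem}[Laarakker \cite{Laa1}]\label{thm:Laa}
There are series $A,B,\{C_{ij}\}_{1\leq i\leq j\leq r-1}$, depending only on $r$, such that
\begin{equation}\label{eq:Laa}
\frac{\sfZ(0)}{(y^{\frac12}-y^{-\frac12})^\chi}=A^\chi B^{K^2}\sum_{\bfa\in H^2(S,\Z)^{r-1}}\delta_{c_1,\sum_iia_i}\prod_i\SW(a_i)\prod_{i\leq j}C_{ij}^{a_ia_j}.
\end{equation}
\end{theorem}

We use the normalization of \cite{AKL}, recalled in Section \ref{sec:nested}. If $\sfZ(0)$ is defined by Joyce-Song pairs, then \eqref{eq:Laa} also holds in the presence of strictly semistable objects \cite{Laa2}. By \cite{Tho,Laa1},
\[
A=\frac{(-1)^{r-1}q^{-\frac r2}}{y^{\frac r2}-y^{-\frac r2}}\prod_{n\geq1}\frac1{(1-q^{rn})^{10}(1-y^rq^{rn})(1-y^{-r}q^{rn})}.
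\]
For $I\subset\{1,\dots,r-1\}$, let $C_I=B\prod_{i\leq j\in I}C_{ij}$ and $\|I\|=\sum_{i\in I}i$. Let $\eta$ be the Dedekind eta function, and let
\[
\Theta_\ell=\sum_{v\in\Z^r,\ \sum v_i=\ell}q^{\frac1{2r}\sum_{i<j}(v_i-v_j)^2}y^{\frac12\sum_{i<j}(v_i-v_j)}
\]
be the theta functions of the lattice $A_{r-1}$. Our starting point is \cite[Theorem 1.6]{AKL}, in the form obtained in Section 4.3 of that paper.

\begin{theorem}[Arbesfeld-Kool-Laarakker]\label{thm:AKL}
For all $i\leq j$ and all $\ell$,
\[
C_{ij}=C_{r-j,r-i},\qquad\sum_{\|I\|\equiv\ell\bmod r}C_I^{-1}=\frac{\Theta_\ell}{\eta^r}.
\]
\end{theorem}

These relations concern $f=0$, and they determine $\sfZ(0)$ only for $r=2$. Formulae for $\sfZ(0)$ were conjectured in \cite{GK} for $r=3$ and in \cite{GKL} for $r=4,5$.

\subsection{A closed formula with insertions}
Our main result determines $\sfZ(f)$ for all $r$ and $f$. Set
\[
\theta(z;p)=\prod_{n\geq0}(1-p^nz)(1-p^{n+1}/z),\quad\theta(z)=\theta(z;q^r),\quad X(z)=y^{\frac{r-1}2}\frac{\theta(y^{-r/2}z)}{\theta(y^{r/2}z)},
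\]
and $[n]_y=(y^{n/2}-y^{-n/2})/(y^{1/2}-y^{-1/2})$. By Hensel's lemma, there are unique invertible power series $z_1,\dots,z_{r-1}\in\Q(y^{\frac12})[[q]]$ and $w\in\C(x)[[q]]$ with
\begin{equation}\label{eq:node}
X(q^iz_i)=y^iX(z_i),\qquad X(w(x))=x.
\end{equation}
One finds $z_i=-[i]_y/[r-i]_y+O(q)$. We put
\begin{equation}\label{eq:D}
D(x)=\sum_{k<0\leq l}\log\Big(1-q^{l-k}\frac{w(xy^k)}{w(xy^l)}\Big)\in\C(x)[[q]].
\end{equation}

For $n\neq0$, let $g_n(d)=q^{n\bar d}/(1-q^{rn})$, where $\bar d\in\{0,\dots,r-1\}$ is the residue of $d$ modulo $r$. For $0\leq j<r$ and $0<i<r$, we define the following elements of $\cR:=\C[[z,q/z]]$:
\begin{align}
\xi_j&=\Big(\frac{r-1}2-j\Big)m+\sum_{n\neq0}\frac{y^{rn/2}-y^{-rn/2}}n\,g_n(j)z^n,\label{eq:xi}\\
\omega_{ij}&=\mathbf 1_{j<i}-\frac ir+\sum_{n\neq0}\big(g_n(j)-g_n(j-i)\big)(z/z_i)^n.\label{eq:omega}
\end{align}
We write $\{\cdot\}_n\colon\cR\to\C[[q]]$ for the coefficient of $z^n$, and $\oint$ for $\{\cdot\}_0$. Finally, let
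\begin{align*}
\mathsf Q(\varphi,\psi)&=-\sum_{j,l=0}^{r-1}\sum_{n\neq0}n\,g_n(j-l)\,\{\varphi'(\xi_l)\}_n\,\{\psi'(\xi_j)\}_{-n},\\
\Psi(f,\bfa)&=\sum_{j=0}^{r-1}\oint\Big(f(\xi_j)+f'(\xi_j)\Big(\frac K2\frac{d\xi_j}{dm}+\sum_{i=1}^{r-1}\Big(a_i-\frac K2\Big)\omega_{ij}\Big)\Big)\\
&\qquad+\frac12\mathsf Q(f,f)-\frac K2\sum_{j=0}^{r-1}\Res_{\xi=(\frac{r-1}2-j)m}f''(\xi)D(e^\xi)\,d\xi .
\end{align*}
Products are taken in $H^*(S,\C)$, so that $\Psi(f,\bfa)\in H^*(S,\C)[[q]]$. We set $C_{ji}=C_{ij}$.

\begin{theorem}\label{thm:main}
For any $r\geq2$ and any insertion $f$, we have
\begin{equation}\label{eq:main}
\frac{\sfZ(f)}{(y^{\frac12}-y^{-\frac12})^\chi}=A^\chi B^{K^2}\sum_{\bfa}\delta_{c_1,\sum_iia_i}\prod_i\SW(a_i)\prod_{i\leq j}C_{ij}^{a_ia_j}\cdot\exp\int_S\Psi(f,\bfa).
\end{equation}
The series $C_{ij}$ are given by
\begin{align}
C_{ij}&=q^{\frac{ij}r}\,\frac{\theta(q^iz_i/z_j)\,\theta(q^{-j}z_i/z_j)}{\theta(z_i/z_j)\,\theta(q^{i-j}z_i/z_j)}\qquad(i\neq j),\label{eq:Cij}\\
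\Pi_i:=C_{ii}^2\prod_{j\neq i}C_{ij}&=q^{-\frac{i(r-i)}2}(-z_i)^i\Big(y^{\frac i2}\,\frac{\theta(y^{r/2}q^iz_i)}{\theta(y^{r/2}z_i)}\Big)^r.\label{eq:Cii}
\end{align}
\end{theorem}

The sign of $C_{ii}$ is fixed by its leading term \eqref{eq:lead}. The case $\ell=0$ of Theorem \ref{thm:AKL} then gives $B=\eta^r\Theta_0^{-1}\sum_{\|I\|\equiv0}\prod_{i\leq j\in I}C_{ij}^{-1}$. Hence every term of \eqref{eq:main} is explicit.

\subsection{A Verlinde formula}
For $L\in H^2(S,\Z)$, the class $\tau(-L\xi^2/2)$ is the Donaldson class $\mu(L)$. So $\sfZ(-L\xi^2/2)$ generates the vertical contributions to $\chi(N,\widehat\cO_N^{\vir}\otimes\mu(L))$. Define
\[
V_i=\prod_{n\geq1}\Big(\frac{1-y^{-r/2}q^nz_i}{1-y^{r/2}q^nz_i}\Big)^{n(\delta_{n,0}-\delta_{n,i})}\Big(\frac{1-y^{-r/2}q^n/z_i}{1-y^{r/2}q^n/z_i}\Big)^{n(\delta_{n,0}-\delta_{n,-i})}.
\]

\begin{corollary}\label{cor:Verlinde}
For $f=-L\xi^2/2$, the exponential in \eqref{eq:main} equals
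\begin{multline*}
\prod_{n\geq1}\Big(\frac{(1-q^{rn})^2}{(1-y^rq^{rn})(1-y^{-r}q^{rn})}\Big)^{\frac{r^2n^2}2L^2}\Big(\frac{1-y^{-r}q^{rn}}{1-y^rq^{rn}}\Big)^{\frac{r^2n}2LK}\\
\times\prod_{i=1}^{r-1}y^{-\frac{i(r-i)}2a_iL}\,V_i^{(a_i-\frac K2)L}.
\end{multline*}
\end{corollary}

For $r=2$ we have $z_1=-1$, and we recover the monopole formula predicted by G\"ottsche-Kool-Williams \cite[Conjecture 1.3]{GKW}. Their variables are $a=K-a_1$ and $x=q^{1/4}$.

\subsection{Ranks 4 and 5}
Now let $y=1$. Write $T_\ell=\Theta_0/\Theta_\ell$ and $\mathsf c_I=C_I\Theta_0/\eta^r$, and abbreviate $\mathsf c_{\{1,3\}}$ to $\mathsf c_{13}$, and so on. Ramanujan's octic continued fraction and the Rogers-Ramanujan continued fraction have the product expansions \cite{Duk}
\[
u(q)=\sqrt2\,q^{\frac18}\prod_{n\geq1}\frac{1+q^{2n}}{1+q^{2n-1}},\qquad R=q^{\frac15}\,\frac{\theta(q;q^5)}{\theta(q^2;q^5)}.
\]
Each $\mathsf c_I$ has positive leading coefficient and is unchanged when $I$ is reflected by $i\mapsto r-i$. The next two theorems therefore account for all $I$.

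\begin{theorem}\label{thm:rk4}
Let $r=4$, $U=u(q^2)^4$ and $Z=C_{12}$. Then $Z+Z^{-1}=3(U^{\frac12}+U^{-\frac12})$ and
\begin{gather*}
\mathsf c_\varnothing=\frac{Z-Z^{-1}}{(UT_2)^{-1}-Z^{-1}},\qquad\mathsf c_{13}=\frac{Z^{-1}-Z}{(UT_2)^{-1}-Z},\qquad\mathsf c_2=\frac{\mathsf c_\varnothing}{UZ},\qquad\mathsf c_{123}=\frac{Z\mathsf c_{13}}U,\\
\mathsf c_1=T_1(1+U),\qquad\mathsf c_{23}=T_1(1+U^{-1}).
\end{gather*}
\end{theorem}

\begin{theorem}\label{thm:rk5}
Let $r=5$ and $Z=C_{12}C_{13}$. Then $Z+Z^{-1}=\frac6{25}(8R^{-5}-13-8R^5)$ and
\[
\mathsf c_{24}=\beta_1:=\tfrac1{25}T_1(3R^{-5}+2-8R^5),\qquad\mathsf c_{34}=\beta_2:=\tfrac1{25}T_2(8R^{-5}+2-3R^5).
\]
The pairs $\{\mathsf c_1,\mathsf c_{123}\}$ and $\{\mathsf c_2,\mathsf c_{124}\}$ are, respectively, the roots of
\begin{gather*}
x^2-\tfrac45\beta_1(\beta_1T_1^{-1}-1)(1+3R^{-5})\,x+\tfrac45\beta_1^2(1+3R^{-5}),\\
x^2-\tfrac45\beta_2(\beta_2T_2^{-1}-1)(1-3R^5)\,x+\tfrac45\beta_2^2(1-3R^5).
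\end{gather*}
Finally,
\[
\mathsf c_\varnothing^2=\frac{Z\mathsf c_1^2\mathsf c_2^2}{\beta_1\beta_2},\qquad\mathsf c_{14}^2=\frac{\mathsf c_1^2\mathsf c_{124}^2}{Z\beta_1\beta_2},\qquad\mathsf c_{23}^2=\frac{\mathsf c_{123}^2\mathsf c_2^2}{Z\beta_1\beta_2},\qquad\mathsf c_{1234}^2=\frac{Z\mathsf c_{123}^2\mathsf c_{124}^2}{\beta_1\beta_2}.
\]
\end{theorem}

On a minimal surface of general type, the basic classes are $0$ and $K$, with invariants $1$ and $(-1)^\chi$. The series called $\Phi_{r,S,c_1}$ in \cite{GKL} is then $\sum_I\delta_{c_1,\|I\|K}(-1)^{|I|\chi}\mathsf c_I^{K^2}$. Thus Theorems \ref{thm:rk4} and \ref{thm:rk5} prove \cite[Conjectures 1.6 and 1.7]{GKL}, which were checked there modulo $q^{13}$. Theorem \ref{thm:main} also supplies a refinement in rank $5$, for which \cite{GKL} had no conjecture.

\subsection{Method and earlier work}
As in \cite{AKL}, we pass to the Nekrasov partition function with adjoint matter. We then study it through its spectral curve. The pole cancellation in Lemma \ref{lem:loop} is a form of Nekrasov's Dyson-Schwinger equations \cite{Nek2}. The infinite product \eqref{eq:Phi} is the K-theoretic version of a construction of Nekrasov-Pestun \cite{NP}; see also Grekov-Nekrasov \cite{GN}, who treat rank one with higher times. The curve itself goes back to \cite{DW,Nek1}, and its relation to limit shapes to \cite{NO}. Donagi-Witten \cite{DW} observed that at massive vacua it degenerates to an unramified cover of an elliptic curve. For physical computations in rank $2$, see \cite{MM,FK}.

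We do not treat descendents of $1\in H^0(S)$. They would require the second order terms of the equation in Lemma \ref{lem:loop}, which we only solve to first order. For the same reason, we take $A$ from \cite{Tho,Laa1} and obtain $B$ from Theorem \ref{thm:AKL}.

\section{Nested Hilbert schemes}\label{sec:nested}

In this section, we recall the reduction to Hilbert schemes of points from \cite{GT,Laa1,AKL} and observe that it allows insertions.

\subsection{Reduction to $\Hilb^{\bfn}(S)$}
Let $\Hilb^{\bfn}(S)=\prod_{j=0}^{r-1}\Hilb^{n_j}(S)$, with universal ideal sheaves $\cI_j$. Given algebraic classes $\bfa$, choose line bundles $L_j$ with $a_i=c_1(L_{i-1}\otimes L_i^*)$.

The vertical component is a union of nested Hilbert schemes, each embedded in some $\Hilb^{\bfn}(S)\times\prod_i|K-a_i|$. By \cite[Theorem 5.6]{GT}, the virtual class pushes forward to $\prod_i\SW(K-a_i)$ times a product of Euler classes on $\Hilb^{\bfn}(S)\times\{\mathrm{pt}\}$. This push-forward vanishes for those nested Hilbert schemes which contain unstable pairs \cite[Section 3]{Laa1}. Consequently, the $\bfa$-term of \eqref{eq:Laa} is the product of a factor independent of $\bfn$ and the value at $f=0$ of
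\[
\sfG_{S,\bfa}(f):=\sum_{\bfn}q^{|\bfn|}\int_{\Hilb^{\bfn}(S)}e^{\tau(f)}\ch(\Upsilon_{S,\bfa,\bfn})\td(\Hilb^{\bfn}(S)).
\]
Here $\Upsilon_{S,\bfa,\bfn}$ is the class of \cite[Section 2.3]{AKL}, and $\tau(f)$ is formed from $\bigoplus_j\cI_j\otimes L_j\otimes y^{-j}$.

The universal sheaf $\EE$ extends to the ambient space, and the extension restricts to this direct sum over $\Hilb^{\bfn}(S)\times\{\mathrm{pt}\}$. By the projection formula, $\sfZ(f)$ is obtained by multiplying the $\bfa$-term of \eqref{eq:Laa} by $\sfG_{S,\bfa}(f)/\sfG_{S,\bfa}(0)$. So \eqref{eq:main} will follow from
\begin{equation}\label{eq:goal}
\sfG_{S,\bfa}(f)/\sfG_{S,\bfa}(0)=\exp\int_S\Psi(f,\bfa).
\end{equation}

\subsection{Universality}\label{sec:univ}
The series $\sfG_{S,\bfa}(f)$ makes sense for every smooth projective surface, connected or not, and all algebraic $\bfa$. We use two properties of $\Upsilon_{S,\bfa,\bfn}$.
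\begin{enumerate}
\item Its Chern character is a universal expression in the Chern classes of the complexes $R\pi_*(L_i^*L_j)-R\mathcal Hom_\pi(\cI_iL_i,\cI_jL_j)$.
\item If $S$ is toric, the contribution of a torus fixed point to $\sfG_{S,\bfa}(0)$ is a product over the toric charts. Each factor is the corresponding fixed point contribution to the symmetrized $\chi_{-y}$-genus of the moduli space of framed sheaves on $\PP^2$, with framing weights $L_jy^{-j}$ \cite[Sections 2.6 and 4.1]{AKL}.
\end{enumerate}
Fix the functions $f_b$. By (1), the universality theorem of \cite{EGL} applies, in the version for products of Hilbert schemes and slant products given in \cite[Section 5]{GNY}. After dividing $\sfG_{S,\bfa}(f)$ by its constant term, each coefficient is therefore a universal polynomial in the intersection numbers of $K$, $c_2(S)$, the $a_i$ and the $\gamma_b$.

The series $C_{ij}$ are defined as follows \cite[Section 2.4]{AKL}. One has
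\[
\sfG_{S,\bfa}(0)=\overline A^{\chi}\,\overline B^{K^2}\prod_i\overline E_i^{a_iK}\prod_{i\leq j}\overline E_{ij}^{a_ia_j}
\]
for universal series with constant term $1$, and for $i<j$ one sets
\begin{equation}\label{eq:lead}
C_{ii}=\binom ri_y^{-1}q^{-\frac{i(r-i)}{2r}}\,\overline E_i\overline E_{ii},\qquad C_{ij}=\frac{[j]_y[r-i]_y}{[j-i]_y[r]_y}\,q^{-\frac{i(r-j)}r}\,\overline E_{ij}.
\end{equation}

\section{Moduli of framed sheaves}\label{sec:framed}

In this section, we compute descendents on moduli spaces of framed sheaves to first order in the equivariant parameters of $\C^2$. The framing weights are arbitrary.

\subsection{The partition function}
Let $t_1=e^{\epsilon_1}$ and $t_2=e^{\epsilon_2}$ be the weights of the coordinate functions on $\C^2$. Put $\varepsilon=\epsilon_1+\epsilon_2$, $\kappa=t_1t_2$ and $\tilde y=y\kappa^{-1/2}$. Let $e_j=e^{\alpha_j}$ be the framing weights, which we always assume to be distinct. We call $(\alpha,m)$ \emph{generic} if $y$ is not a root of unity and $e_i/e_j\notin y^\Z$ for $i\neq j$.

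The torus fixed framed sheaves are indexed by $r$-tuples $\lambda$ of partitions \cite{NY}. A box $(a,b)\in\Z_{\geq0}^2$ of $\lambda_j$ has weight $e_jt_1^at_2^b$. The derived fibre of the sheaf at the origin and the tangent space have characters
\[
\cE_\lambda=\sum_je_j-(1-t_1)(1-t_2)\sum_{\square\in\lambda}\mathrm{wt}(\square),\qquad T_\lambda=\frac{\cE_\varnothing^*\cE_\varnothing-\cE_\lambda^*\cE_\lambda}{(1-t_1)(1-t_2)}.
\]
For $\varphi$ holomorphic near $\{\alpha_0,\dots,\alpha_{r-1}\}$, we define $\varphi(\cE_\lambda)$ additively by $e_jt_1^at_2^b\mapsto\varphi(\alpha_j+a\epsilon_1+b\epsilon_2)$. Given such functions $f_b$ and formal variables $s_b$, set
\begin{gather*}
\cZ_\lambda=q^{|\lambda|}\prod_{v\in T_\lambda}\frac{\tilde y^{-\frac12}-\tilde y^{\frac12}v^{-1}}{1-v^{-1}}\cdot\exp\Big(\sum_b\frac{s_bf_b(\cE_\lambda-\cE_\varnothing)}{\epsilon_1\epsilon_2}\Big),\\
\cZ=\sum_\lambda\cZ_\lambda,\qquad\cF=\sum_bs_bf_b(\cE_\varnothing)+\epsilon_1\epsilon_2\log\cZ.
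\end{gather*}
After the substitution $m\mapsto m+\varepsilon/2$, the product over $T_\lambda$ is the contribution of $\lambda$ to the symmetrized $\chi_{-y}$-genus. Statements like the following are well known, cf.~\cite{NY}.

\begin{lemma}\label{lem:reg}
$\cF$ is a power series in $q,\epsilon_1,\epsilon_2$ and the $s_b$. It is symmetric in $\epsilon_1,\epsilon_2$, and its coefficients are holomorphic in $(\alpha,m)$ wherever the $e_j$ are distinct.
\end{lemma}

\begin{proof}
Symmetry follows by transposing partitions. Since $T_\lambda$ is an honest representation, $\cZ_\lambda$ is a power series with holomorphic coefficients, divided by a product of integral linear forms in $\epsilon_1,\epsilon_2$. We may therefore assume that $(\alpha,m)$ is generic. We may also replace $\tilde y$ by $y$.

Let $\Gamma_n(\epsilon_1,\epsilon_2)$ be the coefficient of $q^n$ in $\log\cZ$. The four fixed points $o$ of $\PP^1\times\PP^1$ have weights $(\pm\epsilon_1,\pm\epsilon_2)$. Let $\beta$ be an equivariant divisor class, and take the product over $o$ of the series $\cZ$ with these weights and with $q$ replaced by $qe^{\beta|_o}$. By localization, this is a generating series of equivariant integrals over the projective varieties $\Hilb^{\bfn}(\PP^1\times\PP^1)$. The integrand is a product of characteristic classes of the complexes $R\pi_*\cO-R\mathcal Hom_\pi(\cI_i,\cI_j)$ and exponentials of descendents, among them $-\pi_*(\beta\ch_2\cI_j)$. Taking logarithms, we see that $\sum_oe^{n\beta|_o}\Gamma_n(\pm\epsilon_1,\pm\epsilon_2)$ is a power series.

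For $k=1,2$, there is a class $\beta_k$ which restricts to $\epsilon_k$ at the two points with $k$th weight $+\epsilon_k$, and to $0$ at the other two. The alternating sum over $\beta=0,\beta_1,\beta_2,\beta_1+\beta_2$ shows that $(1-e^{n\epsilon_1})(1-e^{n\epsilon_2})\Gamma_n(\epsilon_1,\epsilon_2)$ is a power series.
\end{proof}

We write $\cF=F+\varepsilon F^{(1)}+O(\epsilon^2)$ and $\langle\,\cdot\,\rangle=\cZ^{-1}\sum_\lambda\cZ_\lambda(\cdot)$. A dot denotes $q\,\partial/\partial q$. If $s_\varphi$ is an additional variable attached to $\varphi$, then $\langle\varphi(\cE_\lambda)\rangle=\partial\cF/\partial s_\varphi$. Setting $s_\varphi=\epsilon_1\epsilon_2$ gives
\begin{equation}\label{eq:factor}
\langle e^{\varphi(\cE_\lambda)}\rangle\equiv e^{\langle\varphi(\cE_\lambda)\rangle}\mod\epsilon_1\epsilon_2.
\end{equation}
For $\varphi=\xi^2/2$, we have $\varphi(\cE_\lambda)=\frac12\sum_j\alpha_j^2-\epsilon_1\epsilon_2|\lambda|$. For this $\varphi$ we obtain
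\begin{equation}\label{eq:Matone}
\dot\cF=\tfrac12\textstyle\sum_j\alpha_j^2-\langle\varphi(\cE_\lambda)\rangle.
\end{equation}

\subsection{Cancellation of poles}
Let $x=e^\xi$. For the rest of Section \ref{sec:framed}, we keep a single variable $s$, attached to the function $x^n$ for some $n\geq1$. On functions of $x$, a prime denotes $x\,\partial/\partial x$, and a superscript $\pm$ denotes the substitution $x\mapsto xy^{\pm1}$.

Let $Y_\lambda(x)=\prod_{v\in\cE_\lambda}(x-v)$. Define $Y,h,k\in\C(x)[[q]]$ by
\[
\exp\langle\log Y_\lambda(x)\rangle=Y\cdot(1+\varepsilon h+sk+\cdots),
\]
where the omitted terms are at least quadratic in $\epsilon_1,\epsilon_2,s$. These series determine descendents through
\begin{equation}\label{eq:res}
\langle\varphi(\cE_\lambda)\rangle=\sum_j\Res_{\xi=\alpha_j}\varphi\,d\langle\log Y_\lambda\rangle.
\end{equation}

Let $\mathcal V$ be the space of derivatives $\phi'$ of rational functions $\phi$ on $\PP^1$ with poles only at the $e_j$. Elements of $\mathcal V$ vanish at $0$ and $\infty$, and a non-zero element has a pole of order at least two. The Taylor coefficients of $\log(Y_\lambda/Y_\varnothing)$ in $\epsilon_1,\epsilon_2$ are combinations of derivatives of $\log(1-e_j/x)$ of order at least two. Hence $\log(Y/Y_\varnothing)$, $h$ and $k$ lie in $q\mathcal V[[q]]$.

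Let $\cA\subset\C(x)[[q]]$ be the ring of series whose coefficients are regular at every $e_j$. Put $\tY=qY^+Y^-/Y$.

\begin{lemma}\label{lem:loop}
For generic $(\alpha,m)$, the following series lie in $\cA$:
\begin{gather}
Y+\tY,\label{eq:loop0}\\
Yh+\tY(h^++h^--h)+\tfrac12(Y+\tY)Y'/Y,\label{eq:loop1}\\
Yk+\tY(k^++k^--k-n^2x^n).\label{eq:loop2}
\end{gather}
\end{lemma}

\begin{proof}
Let $\epsilon_1,\epsilon_2$ be small and generic. The zeros of $Y_\lambda(x)$ are the weights of the boxes that can be added to $\lambda$. The poles of $Y_\lambda(\kappa x)$ are the weights of the boxes that can be removed. All of them are simple.

Let $\mu$ be obtained from $\lambda$ by adding a box of weight $x_0$. Then
\[
T_\mu-T_\lambda=x_0\cE_\lambda^*+(\kappa x_0)^{-1}\cE_\mu.
\]
Replace the two displayed occurrences of $x_0$ by a variable $x$. The terms $x/x_0-x_0/x$ of the resulting character cancel at $x=x_0$, but their contribution to the product in the definition of $\cZ_\lambda$ tends to $-1$. Therefore
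\[
\frac{\cZ_\mu}{\cZ_\lambda}=-\mathsf q(x_0)\lim_{x\to x_0}\frac{Y_\lambda(x/\tilde y)\,Y_\mu(\kappa\tilde yx)}{Y_\lambda(x)\,Y_\mu(\kappa x)},\qquad\mathsf q(x)=q\exp\Big(-s\frac{(1-t_1^n)(1-t_2^n)}{\epsilon_1\epsilon_2}x^n\Big).
\]
Moreover, $Y_\mu(\kappa\tilde yx_0)=c\,Y_\lambda(\kappa\tilde yx_0)$, where
\[
c=\frac{(1-t_1\tilde y)(1-t_2\tilde y)}{(1-\tilde y)(1-\kappa\tilde y)}\equiv1\mod\epsilon_1\epsilon_2.
\]
It follows that the poles near the $e_j$ cancel in pairs in
\[
\Big\langle Y_\lambda(\kappa x)+c\,\mathsf q(x)\frac{Y_\lambda(x/\tilde y)Y_\lambda(\kappa\tilde yx)}{Y_\lambda(x)}\Big\rangle.
\]
So its product with any polynomial integrates to zero over a fixed small circle around $e_j$. The same then holds for its Taylor coefficients in $\epsilon_1,\epsilon_2,s$, which therefore lie in $\cA$. Now substitute $x\mapsto\kappa^{-1/2}x$, apply \eqref{eq:factor}, and take the coefficients of $1$, $\varepsilon$ and $s$.
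\end{proof}

\subsection{The spectral curve}
For the rest of Section \ref{sec:framed}, we put $w=y^{r/2}Y/Y^+$ and define $D$ by \eqref{eq:D}. We will also define series $\xi_j$ for arbitrary $\alpha$. Lemma \ref{lem:Higgs} shows that $w,D,\xi_j$ specialize to the series of the introduction. Let $w_l=q^{-l}w(xy^l)$ and
\begin{equation}\label{eq:Phi}
\Phi(x,z)=Y(x)\prod_{l\geq0}(1-z/w_l)\prod_{l<0}(1-w_l/z).
\end{equation}
Since $w_l^+=qw_{l+1}$, we have
\begin{equation}\label{eq:quasi}
\Phi(xy,qz)=-y^{r/2}z^{-1}\Phi(x,z).
\end{equation}
Let $\mathfrak m$ be the maximal ideal of $\cR$.

\begin{proposition}\label{prop:curve}
There are $U_d\in\C[[q]]$, with $U_r=1$, and $\xi_j\in\alpha_j+\mathfrak m$ such that
\begin{equation}\label{eq:curve}
\Phi=\sum_{d=0}^rU_d\,x^d\,\theta(y^{d-r/2}z;q)=\theta(y^{r/2}z;q)\prod_j(x-e^{\xi_j}).
\end{equation}
At $\epsilon_1=\epsilon_2=s=0$, we have
\begin{equation}\label{eq:onept}
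\langle\varphi(\cE_\lambda)\rangle=\sum_j\oint\varphi(\xi_j).
\end{equation}
Moreover, $\Phi$ is the only series of the form \eqref{eq:curve} with $\oint\xi_j=\alpha_j$ for all $j$.
\end{proposition}

\begin{proof}
For the first equality we may assume, by Lemma \ref{lem:reg}, that $(\alpha,m)$ is generic. The factors of \eqref{eq:Phi} with $l\neq0,-1$ are then regular at the $e_j$. So is the remaining product
\[
Y(1-z/w_0)(1-w_{-1}/z)=Y+\tY-y^{-r/2}zY^+-y^{r/2}qY^-/z,
\]
by \eqref{eq:loop0}. By \eqref{eq:quasi}, $\Phi$ is regular on all of $e_jy^\Z$, so it is a polynomial in $x$. As $x\to\infty$, we have $\Phi/x^r\to\theta(y^{r/2}z;q)$. By \eqref{eq:quasi} again, the coefficient of $x^d$ is a multiple of $\theta(y^{d-r/2}z;q)$. Since $\Phi\equiv Y_\varnothing$ modulo $\mathfrak m$, Hensel's lemma gives the factorization.

Applying $\oint\log(\,\cdot\,/Y_\varnothing)$ to \eqref{eq:Phi} and \eqref{eq:curve}, we get
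\[
\log\frac Y{Y_\varnothing}=\sum_j\oint\log\frac{x-e^{\xi_j}}{x-e_j}.
\]
Now \eqref{eq:res} gives \eqref{eq:onept}. If $\varphi$ is linear near each $\alpha_j$, then $\varphi(\cE_\lambda)=\varphi(\cE_\varnothing)$. Hence $\oint\xi_j=\alpha_j$.

Suppose that the coefficients $U_d$ of two solutions differ by $u_dq^N+O(q^{N+1})$. Then their values of $\oint\xi_j$ differ by $-q^N\sum_{d<r}u_de_j^d/Y_\varnothing'(e_j)+O(q^{N+1})$. A polynomial of degree less than $r$ with $r$ zeros vanishes, so all $u_d$ are zero.
\end{proof}

The same construction describes the dependence on $s$. Put
\[
\hat k=k-\frac{n^2x^n}{y^n+y^{-n}-2}.
\]
By \eqref{eq:loop0} and \eqref{eq:loop2}, the series $Y(1+s\hat k)$ also satisfies \eqref{eq:loop0} modulo $s^2$. Substituting it for $Y$ in $w$ and in \eqref{eq:Phi}, we obtain $\Phi+s\Phi_s$. As above, $\Phi_s$ is a polynomial in $x$, of degree at most $r+n$, which satisfies \eqref{eq:quasi}. Let $\partial_s\xi_j=-(\Phi_s/\Phi')|_{x=e^{\xi_j}}$ be the resulting deformation of the roots. We have $\hat k=\oint\Phi_s/\Phi$. Expanding $\Phi_s/\Phi$ in partial fractions and using \eqref{eq:res}, we find at $\epsilon_1=\epsilon_2=s=0$
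\begin{equation}\label{eq:twopt}
\partial_s\langle\psi(\cE_\lambda)\rangle=\sum_j\oint\psi'(\xi_j)\,\partial_s\xi_j,\qquad\oint\partial_s\xi_j=0.
\end{equation}
The second identity is the case of locally linear $\psi$.

\subsection{The first correction}

\begin{proposition}\label{prop:h}
We have $h=-\frac12D'$. Consequently, when all variables $s_b$ are zero,
\[
\frac{\partial F^{(1)}}{\partial s_\varphi}=-\frac12\sum_j\Res_{\xi=\alpha_j}\varphi''D\,d\xi,\qquad F^{(1)}=0.
\]
\end{proposition}

\begin{proof}
We may assume that $(\alpha,m)$ is generic. Both $Y+\tY$ and $Y\tY$ lie in $\cA$, hence so does every symmetric polynomial in $Y,\tY$ over $\cA$. We have
\[
(w_0,w_{-1})=\frac{y^{r/2}}{Y^+}\,(Y,\tY),\qquad\Big(\frac q{w_0},\frac q{w_{-1}}\Big)=\frac{y^{-r/2}}{Y^-}\,(\tY,Y),
\]
and $q^lw_l$ is a unit of $\cA$ for $l\neq0,-1$. So exchanging $Y$ and $\tY$ exchanges $w_0$ and $w_{-1}$. For $d\neq0$, the series $D(xy^d)=\sum_{j<d\leq l}\log(1-w_j/w_l)$ is invariant under this exchange, and thus lies in $\cA$. Hence $D$ has poles only at the $e_j$, and $D'\in\mathcal V[[q]]$.

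Let
\[
G(Y,\tY)=\sum_{l\leq-2}\log(1-w_l/w_0)-\sum_{l\geq1}\log(1-w_0/w_l).
\]
This is a $q$-adically convergent sum of polynomials in $Y,\tY$ over $\cA$. From the definition of $D$,
\[
2D-D^+-D^-=2\log(1-\tY/Y)+G(Y,\tY)-G(\tY,Y)=2\log(1-\tY/Y)+(Y-\tY)a
\]
for some $a\in\cA$. Since $h^\pm\in\cA$, the condition \eqref{eq:loop1} is equivalent to
\begin{equation}\label{eq:lin}
(Y-\tY)(2h-h^+-h^-)+(Y+\tY)Y'/Y\in\cA.
\end{equation}
Substitute $-\frac12D'$ for $h$. The term involving $a$ lies in $\cA$, because $(Y-\tY)^2$ does. The rest equals
\[
-(Y-\tY)'+(Y-\tY)Y'/Y+(Y+\tY)Y'/Y=(Y+\tY)'\in\cA.
\]
So $-\frac12D'$ solves \eqref{eq:lin}. The lowest coefficient of the difference of two solutions in $\mathcal V[[q]]$ has at most simple poles, and hence vanishes. Thus $h=-\frac12D'$.

The first consequence follows from \eqref{eq:res}. Together with \eqref{eq:Matone}, it gives $\dot F^{(1)}=\frac12(D(\infty)-D(0))=0$.
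\end{proof}

\section{From framed sheaves to Vafa-Witten invariants}

In this section, we prove Theorem \ref{thm:main} and Corollary \ref{cor:Verlinde}. All series and their derivatives are evaluated at the point
\begin{equation}\label{eq:point}
\alpha_j=\Big(\frac{r-1}2-j\Big)m.
\end{equation}
This point is not generic, but the $e_j$ are distinct.

\subsection{$\sfG_{S,\bfa}(f)$ in terms of framed sheaves}
Consider the constant vector fields
\[
\partial_i=\sum_j\Big(\mathbf 1_{j<i}-\frac ir\Big)\frac\partial{\partial\alpha_j}\quad(0<i<r),\qquad\partial_0=\frac\partial{\partial m}+\sum_{i=1}^{r-1}\partial_i.
\]
Then $\partial_0$ is the derivative $d/dm$ along the line \eqref{eq:point}. Put
\[
\nabla=\frac K2\frac\partial{\partial m}+\sum_ia_i\partial_i=\frac K2\partial_0+\sum_i\Big(a_i-\frac K2\Big)\partial_i.
\]

\begin{proposition}\label{prop:G}
We have $\sfG_{S,\bfa}(f)=\exp\int_Se^\nabla\cF$, where we substitute $\varepsilon=K$, $\epsilon_1\epsilon_2=c_2(S)$ and $s_b=\gamma_b$.
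\end{proposition}

\begin{proof}
After twisting by $\det^{-1/r}$, the line bundle $L_jy^{-j}$ has first Chern class $\alpha_j+\sum_ia_i(\mathbf 1_{j<i}-i/r)=e^\nabla\alpha_j$. Suppose that $S$ is a disjoint union of toric surfaces, and lift all classes equivariantly. By property (2) in Section \ref{sec:univ}, the equivariant version of $\log\sfG_{S,\bfa}(f)$ is the sum of $e^\nabla\cF/\epsilon_1\epsilon_2$ over the fixed points of $S$. By Lemma \ref{lem:reg} and localization on $S$, this is the equivariant integral of $e^\nabla\cF$. The claim follows for such $S$.

After division by the common constant term, the coefficients of both sides are universal polynomials in intersection numbers. The vectors of intersection numbers of the above surfaces form a semigroup. Those of $\PP^2$ and $\PP^1\times\PP^1$ already span the ambient vector space, so this semigroup is Zariski dense.
\end{proof}

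\subsection{The nodal curve}
Let $p=q^r$. From now on, a prime on a function of $z$ denotes $z\,\partial/\partial z$, and a dot is taken at fixed $z$. Put $\zeta=\theta'/\theta$. We will use the identities
\begin{gather}
\theta(pz)=\theta(1/z)=-\theta(z)/z,\qquad\zeta(pz)=-\zeta(1/z)=\zeta(z)-1,\notag\\
\log\theta(q^dz)=-\sum_{n\neq0}\frac{g_n(d)}nz^n\qquad(0\leq d<r).\label{eq:logtheta}
\end{gather}
For $j\in\Z$, let $X_j(z)=y^{-j}X(q^jz)$. Then $X_{j+r}=X_j$.

\begin{lemma}\label{lem:Higgs}
At the point \eqref{eq:point}, we have
\[
\Phi=\prod_{j=0}^{r-1}\big(x\,\theta(y^{r/2}q^jz)-e_j\,\theta(y^{-r/2}q^jz)\big).
\]
In particular $e^{\xi_j}=X_j$, and $\xi_j,w,D$ are the series of the introduction.
\end{lemma}

\begin{proof}
The product satisfies \eqref{eq:quasi} and has leading coefficient $\theta(y^{r/2}z;q)$, so it has the form \eqref{eq:curve}. By \eqref{eq:logtheta}, the logarithms of its roots are the series \eqref{eq:xi}, which satisfy $\oint\xi_j=\alpha_j$. So it equals $\Phi$ by Proposition \ref{prop:curve}. By \eqref{eq:Phi}, we have $\Phi(x,w(x))=0$. The factors with $j>0$ equal $x-e_j$ modulo $q$, so $X(w(x))=x$.
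\end{proof}

Let $\KK$ be the completed algebraic closure of $\C(\!(q)\!)$. We use elementary function theory over $\KK$, see \cite[Chapter 2 and Section 5.1]{FP}. Theta functions are analytic on $\KK^*$, and elements of $\cR$ are Laurent series converging on $|q|<|z|<1$. We call a meromorphic function on $\KK^*$ \emph{elliptic} if it is invariant under $z\mapsto pz$. These are the rational functions on the Tate curve $E=\KK^*/p^\Z$.

At $q=0$, we have
\begin{equation}\label{eq:q0}
1-y^{\pm r/2}z_i=y^{\pm i/2}\frac{[r]_y}{[r-i]_y},\qquad1-\frac{z_i}{z_j}=\frac{[j-i]_y[r]_y}{[j]_y[r-i]_y}.
\end{equation}
Hence the points $y^{\pm r/2}$, $z_i$ and $q^iz_i$ of $E$ are pairwise distinct. The elliptic function $X_i/X_0$ has degree two, and takes the value $1$ at $z_i$ and at $q^{r-i}z_{r-i}$. So these are the only such points, and both are simple. Thus the curve $\Phi=0$ has a node for each pair $\{z_i,q^iz_i\}$. Let $\sigma_i$ be the branch of $\xi_0-\xi_i=\log(X_0/X_i)$ which vanishes at $z_i$. We have $\sigma_i'(z_i)\neq0$.

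\begin{lemma}\label{lem:def}
Let $\partial$ be either $\partial_s$ or a non-empty product of the $\partial_1,\dots,\partial_{r-1}$.
\begin{enumerate}
\item There is an elliptic function $\nu$ with $\partial\xi_j=\nu(q^jz)$ for all $j$. Its poles lie among the points $z_i$, $q^iz_i$ and, if $\partial=\partial_s$, the point $y^{-r/2}$.
\item The functions $\nu(z)+\nu(q^iz)$ and $\partial(\sigma_i^2)$ are regular at $z_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
We are given a formal deformation of $\Phi$ which satisfies \eqref{eq:quasi}. Over the field of meromorphic functions, each simple root $X_j$ deforms uniquely. If $x(z)$ is a root, then so is $y^{-1}x(qz)$. Since $X_r=X_0$, this gives the elliptic function $\nu$.

By the implicit function theorem, $\nu$ is regular wherever $X_0$ is a finite, non-zero, simple root. At $z=y^{r/2}$, the root $X_0$ is simple and has a simple zero. The deformed root still vanishes there, because the coefficient of $x^0$ remains a multiple of $\theta(y^{-r/2}z;q)$. So $\nu$ is regular at $y^{r/2}$. If $\partial\neq\partial_s$, the degree in $x$ remains $r$, and the same argument applies to $1/X_0$ at $y^{-r/2}$.

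At $z=z_i$, only the roots $X_0$ and $X_i$ take the value $X(z_i)$. By Weierstrass preparation, their deformations are the roots of a monic quadratic polynomial whose coefficients are regular at $z_i$. Hence the symmetric functions $\xi_0+\xi_i$ and $(\xi_0-\xi_i)^2$ remain regular.
\end{proof}

We will identify $\nu$ by the following observation. For $0<i<r$, the difference $\oint\nu(q^{i-1}z)-\oint\nu(q^iz)$ is the sum of the residues of $\nu\,dz/z$ on $|z|=|q|^i$. The only possible pole on this circle is $q^iz_i$. This gives:

\begin{lemma}\label{lem:unique}
Let $\nu$ be an elliptic function with at most simple poles at the $z_i,q^iz_i$, and no other poles except possibly at $y^{-r/2}$. Suppose that $\nu(z)+\nu(q^iz)$ is regular at $z_i$ for all $i$, and that $\oint\nu(q^jz)=0$ for all $j$. Then $\nu$ is regular at all $z_i,q^iz_i$. If it is also regular at $y^{-r/2}$, then $\nu=0$. \qed
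\end{lemma}

Consider the elliptic function
\[
\omega_i(z)=\zeta(q^{-i}z/z_i)-\zeta(z/z_i)-i/r.
\]
The form $\omega_i\,dz/z$ has residue $-1$ at $z_i$ and $1$ at $q^iz_i$. By \eqref{eq:logtheta}, we have $\omega_i(q^jz)=\omega_{ij}$. By Lemma \ref{lem:def}(2), first derivatives of the $\xi_j$ have at most simple poles at the nodes. Since $\oint\partial_i\xi_j=\partial_i\alpha_j=\oint\omega_{ij}$, Lemma \ref{lem:unique} yields
\begin{equation}\label{eq:dxi}
\partial_i\xi_j=\omega_{ij}.
\end{equation}

\subsection{Insertions}

\begin{proposition}\label{prop:Q}
When all variables $s_b$ are zero, $\partial^2F/\partial s_\varphi\partial s_\psi=\mathsf Q(\varphi,\psi)$.
\end{proposition}

\begin{proof}
Each coefficient of either side depends linearly on finite jets of $\varphi$ at the $\alpha_j$. By interpolation, we may assume $\varphi=x^n$ with $n\geq1$. Write $\partial_s\xi_j=\nu(q^jz)$. By \eqref{eq:twopt} and Lemma \ref{lem:unique}, the only pole of $\nu$ on $E$ is $y^{-r/2}$.

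At this point, $1/X$ is a local coordinate, and $z=w(X)$. The series $\Phi+s\Phi_s$ vanishes at $z=w\cdot(1+s(\hat k-\hat k^+))$. Hence, as Laurent series in $1/X$,
\[
\nu=-\frac{X'}X\,(\hat k-\hat k^+)(X)=-\frac{X'}X\Big(\frac{n^2X^n}{1-y^{-n}}+O(1/X)\Big).
\]
So $\nu+(nX^n)'/(1-y^{-n})$ is analytic on $|p|<|z|<|p|^{-1}$.

Write $\nu=\sum\nu_dz^d$ and $nX^n=\sum b_dz^d$ on $|p|<|z|<1$. On $1<|z|<|p|^{-1}$, the Laurent coefficients are $p^d\nu_d$ and $y^{-rn}p^db_d$. Comparing the two expansions gives
\[
\nu_d=-\frac{d\,b_d}{1-y^{-n}}\cdot\frac{1-y^{-rn}p^d}{1-p^d}\quad(d\neq0),
\]
and $\nu_0=0$ by \eqref{eq:twopt}. We have $\{\varphi'(\xi_l)\}_d=y^{-ln}q^{ld}b_d$. Summing two geometric progressions,
\[
\sum_{l=0}^{r-1}y^{-ln}q^{ld}g_d(j-l)=\frac{q^{jd}}{1-y^{-n}}\Big(\frac{1-y^{-rn}p^d}{1-p^d}-y^{-(j+1)n}\Big).
\]
Therefore
\[
\nu(q^jz)=-\sum_l\sum_{d\neq0}d\,g_d(j-l)\{\varphi'(\xi_l)\}_d\,z^d-\frac1{y^n-1}\,z\frac\partial{\partial z}\varphi'(\xi_j).
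\]
Insert this in \eqref{eq:twopt}. The last term contributes the constant term of a total derivative, which is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, equation \eqref{eq:main}]
Each $\gamma_b$ has positive degree. So Proposition \ref{prop:G} gives
\[
\log\frac{\sfG_{S,\bfa}(f)}{\sfG_{S,\bfa}(0)}=\int_S\Big(\sum_b\gamma_b(1+\nabla)\frac{\partial F}{\partial s_b}+\frac12\sum_{b,c}\gamma_b\gamma_c\frac{\partial^2F}{\partial s_b\partial s_c}+K\sum_b\gamma_b\frac{\partial F^{(1)}}{\partial s_b}\Big),
\]
with all derivatives taken at $s_b=0$. The first term is computed by \eqref{eq:onept} and \eqref{eq:dxi}, the second by Proposition \ref{prop:Q}, and the third by Proposition \ref{prop:h}. They are the three terms of $\Psi(f,\bfa)$. This proves \eqref{eq:goal}.
\end{proof}

\subsection{The universal series}
From now on, all $s_b$ are zero. By \eqref{eq:Matone} and Proposition \ref{prop:curve}, we have for all $\alpha$
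\begin{equation}\label{eq:Fdot}
\dot F=-\frac12\sum_l\oint(\xi_l-\alpha_l)^2.
\end{equation}
We will evaluate derivatives of this expression with the identity
\begin{equation}\label{eq:heat}
\sum_{l=0}^{r-1}g_n(l-a)\,g_{-n}(l-b)=-\frac1n\,\dot g_n(b-a).
\end{equation}
Indeed, if $d=\overline{b-a}$, both sides equal $-q^{nd}(d+(r-d)p^n)/(1-p^n)^2$. Since $\dot g_n(d)$ is divisible by $q^{|n|}$, the sums over $n$ below converge at $|z|=1$.

Equations \eqref{eq:dxi}, \eqref{eq:Fdot} and \eqref{eq:heat} give
\begin{equation}\label{eq:v}
\begin{gathered}
\partial_i\dot F=-\sum_l\oint(\xi_l-\alpha_l)\,\omega_{il}=v_i(z_i),\\
\text{where}\quad v_i(z):=\sum_{n\neq0}\frac{y^{rn/2}-y^{-rn/2}}{n^2}\big(\dot g_n(0)-\dot g_n(i)\big)z^n.
\end{gathered}
\end{equation}
Note that $v_i'=\dot\sigma_i$. Differentiating the equation $\sigma_i(z_i)=0$, we obtain
\begin{equation}\label{eq:vprime}
v_i'(z_i)=-\sigma_i'(z_i)\,\dot z_i/z_i.
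\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}, equations \eqref{eq:Cij} and \eqref{eq:Cii}]
Since $F^{(1)}=0$, the part of $\log\sfG_{S,\bfa}(0)$ which depends on $\bfa$ comes from $\frac12\int_S\nabla^2F$. Comparing coefficients, and writing $\overline E_{ji}=\overline E_{ij}$, we find
\begin{equation}\label{eq:EF}
\overline E_{ij}=\exp(\partial_i\partial_jF)\quad(i\neq j),\qquad(\overline E_i\overline E_{ii})^2\prod_{j\neq i}\overline E_{ij}=\exp(\partial_0\partial_iF).
\end{equation}
By \eqref{eq:lead} and \eqref{eq:q0}, the two sides of \eqref{eq:Cij} have the same leading term. Both sides of \eqref{eq:Cii} have leading term $q^{-i(r-i)/2}[i]_y^i[r-i]_y^{r-i}[r]_y^{-r}$. It remains to compare logarithmic derivatives in $q$.

For \eqref{eq:Cii}, put
\[
\mathsf n(z)=i\log z+\frac r2\log\frac{\theta(y^{r/2}q^iz)\,\theta(y^{-r/2}q^iz)}{\theta(y^{r/2}z)\,\theta(y^{-r/2}z)}.
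\]
Then $\dot{\mathsf n}=\partial_0v_i$ and $\mathsf n'=\partial_0\sigma_i$. Moreover, $\partial_0\log z_i=-(\partial_0\sigma_i/\sigma_i')(z_i)$. Hence \eqref{eq:v} and \eqref{eq:vprime} give
\[
\partial_0\partial_i\dot F=\dot{\mathsf n}(z_i)+\mathsf n'(z_i)\frac{\dot z_i}{z_i}=q\frac d{dq}\,\mathsf n(z_i).
\]
By \eqref{eq:node}, $e^{\mathsf n(z_i)}$ is a constant multiple of $z_i^i\big(\theta(y^{r/2}q^iz_i)/\theta(y^{r/2}z_i)\big)^r$. This proves \eqref{eq:Cii}.

For \eqref{eq:Cij}, both sides are symmetric in $i,j$, so let $i<j$. Put
\[
\mathsf b(z)=\log\frac{\theta(q^iz)\,\theta(q^{r-j}z)}{\theta(z)\,\theta(q^{r+i-j}z)},\qquad\rho=\mathsf b'(z_i/z_j).
\]
The right-hand side of \eqref{eq:Cij} equals $q^{-i(r-j)/r}e^{\mathsf b(z_i/z_j)}$. By \eqref{eq:dxi},
\[
(\partial_j\sigma_i)(z_i)=\omega_j(z_i)-\omega_j(q^iz_i)=\rho,\qquad(\partial_i\sigma_j)(z_j)=-\rho.
\]

Write $\partial_i\partial_j\xi_l=\nu(q^lz)$. By Lemma \ref{lem:def}(2), the function $\sigma_l\,\partial_i\partial_j\sigma_l+\partial_i\sigma_l\,\partial_j\sigma_l$ is regular at $z_l$ for $0<l<r$. If $l\neq i,j$, it follows that $\nu$ has at most simple poles at $z_l$ and $q^lz_l$. For $l=i$, we have $\partial_i\sigma_i\sim-2/\log(z/z_i)$, so the most singular term of $\nu$ at $z_i$ is $\rho\,\sigma_i'(z_i)^{-1}\log(z/z_i)^{-2}$. The case $l=j$ is the same with $-\rho$ in place of $\rho$. Since $\oint\nu(q^lz)=0$ for all $l$, Lemma \ref{lem:unique} applies to the difference of the two sides of
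\[
\nu=\frac\rho{\sigma_i'(z_i)}\,\omega_i'-\frac\rho{\sigma_j'(z_j)}\,\omega_j',
\]
and proves this equation. Now \eqref{eq:Fdot} gives
\[
\partial_i\partial_j\dot F=-\sum_l\oint(\omega_{il}-\partial_i\alpha_l)(\omega_{jl}-\partial_j\alpha_l)-\sum_l\oint(\xi_l-\alpha_l)\,\nu(q^lz).
\]
By \eqref{eq:heat} and \eqref{eq:logtheta}, the first term is
\[
\sum_{n\neq0}\frac1n\big(\dot g_n(0)-\dot g_n(i)-\dot g_n(-j)+\dot g_n(i-j)\big)(z_i/z_j)^n=\dot{\mathsf b}(z_i/z_j).
\]
As in \eqref{eq:v}, we have $\sum_l\oint(\xi_l-\alpha_l)\,\omega_i'(q^lz)=v_i'(z_i)$. So by \eqref{eq:vprime}, the second term is $\rho\,(\dot z_i/z_i-\dot z_j/z_j)$. The two terms add up to $q\frac d{dq}\mathsf b(z_i/z_j)$, as required.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Verlinde}]
A variable $s$ attached to $-\xi^2/2$ replaces $q$ by $qe^s$ and adds $-\frac s2\sum_j\alpha_j^2$ to $\cF$. By Proposition \ref{prop:G} and $F^{(1)}=0$, the exponent in \eqref{eq:main} is
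\[
\frac{L^2}2\,\ddot F+\frac{LK}2\,\partial_0\dot F+\sum_i\Big(a_i-\frac K2\Big)L\;\partial_i\dot F-m\sum_i\frac{i(r-i)}2\,a_iL.
\]
By \eqref{eq:xi} and \eqref{eq:Fdot}, we have $\dot F=r\sum_{d,n\geq1}nd^{-2}(y^{rd}+y^{-rd}-2)p^{dn}$, which gives the first two factors. For $d>0$, we have $\dot g_{\pm d}(i)=\pm d\sum_{n\geq1}n\,\delta_{n,\pm i}\,q^{dn}$. Hence \eqref{eq:v} reads $\partial_i\dot F=\log V_i$.
\end{proof}

\section{Continued fractions}

In this section, we prove Theorems \ref{thm:rk4} and \ref{thm:rk5}. We first translate \eqref{eq:Cij} and \eqref{eq:Cii} into plane geometry, and then compute on explicit cubics.

\subsection{The nodes on a plane cubic}
Clear denominators in the first equation of \eqref{eq:node} and divide by $y-1$. Hensel's lemma then shows that the coefficients of $z_i$ are regular at $y=1$. From now on, $y=1$. Then $z_i=-i/(r-i)+O(q)$ is a zero of the elliptic function
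\[
\sh_i(z)=\zeta(q^iz)-\zeta(z)+i/r.
\]
Its other zero is $q^{-i}/z_i$, and $z_{r-i}=1/z_i$. We read all indices modulo $r$. This is compatible with the definition of $\sh_i$ and with \eqref{eq:Cij}.

Write the group law of $E$ additively. Let $P$ be the class of $q$, which has order $r$. Let $Q_i$ be the class of $z_i$, and $Q_i'=Q_i+iP$. Then $Q_{-i}=-Q_i$, $Q_{-i}'=-Q_i'$, and
\begin{equation}\label{eq:h}
\operatorname{div}\sh_i=(Q_i)+(-Q_i')-(0)-(-iP),\qquad\sh_j(Q+iP)=\sh_{i+j}(Q)-\sh_i(Q).
\end{equation}

Choose a model of $E$ in which $\sy^2$ is a monic cubic in $\sx$. Comparing divisors, we have, up to factors independent of $z$,
\begin{equation}\label{eq:xy}
\sx(z)-\sx(b)\propto\frac{\theta(zb)\,\theta(z/b)}{\theta(z)^2},\qquad\sy(z)\propto\frac{z\,\theta(z^2)}{\theta(z)^4}.
\end{equation}

\begin{lemma}\label{lem:cubic}
\begin{enumerate}
\item After multiplying all $\sh_i$ by a common constant, we have
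\[
\sh_i=k_i+\frac{\sy-\sy(iP)}{\sx-\sx(iP)}\qquad(i\neq0).
\]
Here $k_{-i}=-k_i$, and for $i,j,i+j\neq0$ the line through $iP$ and $jP$ has slope $k_{i+j}-k_i-k_j$. In particular, the line through $iP$ of slope $-k_i$ meets $E$ again in $Q_i$ and $-Q_i'$.
\item For $j\neq\pm i$, we have
\[
C_{ij}C_{i,-j}=\frac{(\sx(Q_i')-\sx(Q_j))(\sx(Q_i)-\sx(Q_j'))}{(\sx(Q_i)-\sx(Q_j))(\sx(Q_i')-\sx(Q_j'))}.
\]
\item The elliptic function $n_i=q^{-i(r-i)/2}(-z)^i\big(\theta(q^iz)/\theta(z)\big)^r$ has divisor $r(-iP)-r(0)$. It satisfies $n_i(Q_i)=\Pi_i$ and $n_i(-Q_i')=\Pi_i^{-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), both $\sh_i$ and the fraction have simple poles at $0$ and $-iP$, with residues at $0$ independent of $i$. This gives the formula. The fraction has no constant term at $0$ in the coordinate $\log z$. So, up to the common constant, $k_i=\zeta(q^i)+\frac ir-\frac12$. This is odd in $i$, and $\sh_j(iP)=k_{i+j}-k_i$.

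Part (2) follows by substituting \eqref{eq:xy} and comparing with \eqref{eq:Cij}. Part (3) follows from \eqref{eq:Cii} and the identity $n_i(z)\,n_i(q^{-i}/z)=1$.
\end{proof}

Below we use the symmetry in Theorem \ref{thm:AKL} without comment. The second equation of that theorem reads
\begin{equation}\label{eq:blowup}
\sum_{\|I\|\equiv\ell}\mathsf c_I^{-1}=T_\ell^{-1}.
\end{equation}
By \eqref{eq:lead}, all $C_{ij}$ have positive leading coefficients. This fixes the signs of all square roots below.

\subsection{Rank 4}

\begin{proof}[Proof of Theorem \ref{thm:rk4}]
We have $z_2=-1$ and $U=q\,\theta(-1)^2/\theta(-q^2)^2$. So \eqref{eq:Cii} gives $\Pi_2=U^{-2}$, that is, $C_{22}Z=U^{-1}$.

The points $2P,Q_2,Q_2'$ have order two. Normalize the model by $\sx(2P)=0$ and $\sx(Q_2)=-1$. Then \eqref{eq:xy} gives $\sx(P)=U$ and $\sx(Q_2')=-U^2$. So we may take
\[
\sy^2=\sx(\sx+1)(\sx+U^2),\qquad P=(U,U(1+U)).
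\]
The tangent at $P$ has slope $1+U$, and $k_2=0$. Hence $k_1=-\frac12(1+U)$. By Lemma \ref{lem:cubic}(1), $a=\sx(Q_1)$ and $a'=\sx(Q_1')$ are the roots of
\[
J(\sx)=\sx(\sx-U)+\tfrac14(1+U)^2(3\sx+U).
\]
We compute
\begin{gather*}
J(-1)=\tfrac14(1+U)(1-U)^2,\qquad J(-U^2)=U\,J(-1),\\
(a'+1)(a+U^2)+(a+1)(a'+U^2)=-\tfrac34(1-U^2)^2.
\end{gather*}
By Lemma \ref{lem:cubic}(2), $Z^2$ is the ratio of the two summands in the last line. Therefore
\[
(Z+Z^{-1})^2=\frac{9(1-U^2)^4}{16\,J(-1)J(-U^2)}=\frac{9(1+U)^2}U.
\]

From $C_{22}Z=U^{-1}$ we get $\mathsf c_{23}=\mathsf c_1/U$, $\mathsf c_2=\mathsf c_\varnothing/(UZ)$ and $\mathsf c_{123}=Z\mathsf c_{13}/U$. The equations \eqref{eq:blowup} for $\ell=1,0,2$ become
\[
\frac{1+U}{\mathsf c_1}=\frac1{T_1},\qquad\frac1{\mathsf c_\varnothing}+\frac1{\mathsf c_{13}}=1,\qquad\frac Z{\mathsf c_\varnothing}+\frac{Z^{-1}}{\mathsf c_{13}}=\frac1{UT_2}.
\]
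Solving them gives the remaining formulae.
\end{proof}

\subsection{Rank 5}
Let $r=5$. For $i=1,2$, put $\Lambda_i=C_{i,-i}\,C_{i,3i}/C_{i,2i}$.

\begin{lemma}\label{lem:five}
Let $t=-R^5$. Then $Z+Z^{-1}=\frac6{25}(8t-13-8t^{-1})$, and
\[
\Lambda_1=\tfrac45(1+3t),\qquad\Pi_1+2+\Pi_1^{-1}=\frac{4(1+3t)^3(8-t)^2}{5^5\,t^2}.
\]
The last two formulae also hold for $\Lambda_2$ and $\Pi_2$, with $t$ replaced by $-1/t$.
\end{lemma}

\begin{proof}
We put $(E,P)$ in Tate normal form and complete the square. For some $t$, this gives
\[
\sy^2=\sx^2(\sx-t)+\tfrac14\big((1-t)\sx-t\big)^2,\qquad P=(0,-\tfrac t2),\qquad2P=(t,\tfrac{t^2}2).
\]
By \eqref{eq:xy}, $-t=\sy(2P)/\sy(P)=q\,\theta(q)^5/\theta(q^2)^5=R^5$. The tangent at $P$ has slope $\frac12(1-t)=k_2-2k_1$. The line through $P$ and $2P$ has slope $\frac12(1+t)=-k_1-2k_2$. Hence
\[
k_1=\tfrac1{10}(t-3),\qquad k_2=-\tfrac1{10}(1+3t).
\]
Let $\Delta=t^2-11t-1$. By Lemma \ref{lem:cubic}(1), $\{\sx(Q_i),\sx(Q_i')\}=\{b_i\pm\sqrt{d_i}\}$, where
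\begin{align*}
25\,b_1&=-3t^2+18t-2,&625\,d_1&=(1+3t)(3t-4)\Delta,\\
25\,b_2&=-2t^2+7t-3,&625\,d_2&=(t-3)(4t+3)\Delta.
\end{align*}

\emph{The series $Z$.} We have $b_1-b_2=-\Delta/25$, so
\[
M:=(b_1-b_2)^2-d_1-d_2=-\tfrac1{625}(3t-4)(4t+3)\Delta.
\]
By Lemma \ref{lem:cubic}(2), $Z^{\pm1}=(M-2\sqrt{d_1d_2})/(M+2\sqrt{d_1d_2})$. Thus
\[
Z+Z^{-1}=2\,\frac{(3t-4)(4t+3)+4(1+3t)(t-3)}{(3t-4)(4t+3)-4(1+3t)(t-3)}=\frac{6(8t^2-13t-8)}{25t}.
\]

\emph{The series $\Pi_1$.} Let $\phi=(\sx+1)\big(\sy-\frac12((1-t)\sx-t)\big)-\sx^2$. Eliminating $\sy$ between $\phi=0$ and the equation of $E$ gives $\sx^5=0$, so $\phi$ has divisor $5(P)-5(0)$. We have $\phi(-2P)=-t^2$, and $n_i(q^{2i})=-1$ for $i=1,2$. Hence $n_1(Q)=\phi(-Q)/t^2$. The points $-Q_1$ and $Q_1'$ lie on the line $\sy=\frac t2+k_1\sx$, on which
\[
\phi=\tfrac15(3t-9)\,\sx^2+\tfrac15(8t-4)\,\sx+t.
\]
By Lemma \ref{lem:cubic}(3),
\begin{align*}
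\tfrac{t^2}2(\Pi_1+2+\Pi_1^{-1})&=\tfrac15(3t-9)(b_1^2+d_1)+\tfrac15(8t-4)\,b_1+t+t^2\\
&=2\cdot5^{-5}\,(64+560t+1585t^2+1305t^3-405t^4+27t^5).
\end{align*}
The polynomial in parentheses is $(1+3t)^3(8-t)^2$.

\emph{The series $\Lambda_1$.} Let $\psi_j(z)=\theta(z/z_j)/\theta(q^{-j}z/z_j)$. The function $\psi=\psi_{-1}\psi_3/\psi_2$ is elliptic, and \eqref{eq:Cij} gives $\Lambda_1=\psi(Q_1')/\psi(Q_1)$. Let $W$ be the class of $z_*=z_1/q^2$, so that $Q_1=W+2P$ and $Q_1'=W-2P$. Comparing divisors by means of \eqref{eq:h}, we find
\[
\psi\propto\frac{\sh_3}{\sh_2}\cdot\frac{\theta(q^2zz_*)\,\theta(q^{-2}z)}{\theta(q^{-2}zz_*)\,\theta(q^2z)}.
\]
The equation $\sh_1(Q_1)=0$ says that $\sh_2(W)=\sh_{-2}(W)$. Evaluate $\psi$ at $q^{\mp2}z_*$ and use \eqref{eq:h}, \eqref{eq:xy} and $\sx(4P)=0$. This gives
\[
\Lambda_1=\frac{(\sh_1-\sh_2)(\sh_{-1}-\sh_2)}{\sh_2^2}(W)\cdot\frac{\sx(W)}{\sx(2W)}.
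\]
Write $W=(\sx,\sy)$. By Lemma \ref{lem:cubic}(1), the equation $\sh_2(W)=\sh_{-2}(W)$ means $\sx-t=t^2/(2k_2)$. Therefore
\begin{gather*}
\sx=\frac{t(1-2t)}{1+3t},\qquad\sy^2=\frac{t^4(3t-4)\Delta}{(1+3t)^3},\\
\sh_2(W)=\frac\sy{\sx-t},\qquad\sh_{\pm1}(W)=\frac\sy\sx\mp\frac\Delta{5(1-2t)}.
\end{gather*}
The first factor of $\Lambda_1$ is then
\[
\frac{t^2}{\sx^2}-\frac{\Delta^2(\sx-t)^2}{25(1-2t)^2\,\sy^2}=\frac{(1+3t)(4t+3)}{(2t-1)(3t-4)}.
\]
The duplication formula gives
\[
\sx(2W)=\frac{(\sx-t)(\sx^3+t\sx^2+t\sx-t^2)}{4\sy^2}=-\frac{5t(4t+3)}{4(1+3t)(3t-4)}.
\]
Combining these, we obtain $\Lambda_1=\frac45(1+3t)$.

The last two computations apply equally with $2P$ in place of $P$ and all indices doubled. The Tate parameter of $(E,2P)$ is $-\sy(4P)/\sy(2P)=-1/t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rk5}]
The equation for $Z$ is part of Lemma \ref{lem:five}. By the definition of $\mathsf c_I$,
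\[
\frac{\mathsf c_{124}}{\mathsf c_2}=\Pi_1,\qquad\frac{\mathsf c_2\mathsf c_{124}}{\mathsf c_{34}^2}=\Lambda_1,\qquad\frac{\mathsf c_{123}}{\mathsf c_1}=\Pi_2,\qquad\frac{\mathsf c_1\mathsf c_{123}}{\mathsf c_{24}^2}=\Lambda_2.
\]
The subsets with $\|I\|\equiv2$ are $\{3,4\}$, $\{2\}$ and $\{1,2,4\}$. So \eqref{eq:blowup} and Lemma \ref{lem:five} give
\[
\frac{\mathsf c_{34}}{T_2}-1=\frac{\mathsf c_{34}}{\mathsf c_2}+\frac{\mathsf c_{34}}{\mathsf c_{124}}=\Big(\frac{\Pi_1+2+\Pi_1^{-1}}{\Lambda_1}\Big)^{\frac12}=\frac{(1-3R^5)(8+R^5)}{25R^5}.
\]
Hence $\mathsf c_{34}=\beta_2$. It follows that $\mathsf c_2\mathsf c_{124}=\Lambda_1\beta_2^2$ and $\mathsf c_2+\mathsf c_{124}=\Lambda_1\beta_2(\beta_2T_2^{-1}-1)$, which is the second quadratic equation.

The subsets with $\|I\|\equiv1$ are $\{2,4\}$, $\{1\}$ and $\{1,2,3\}$. In the same way,
\[
\frac{\mathsf c_{24}}{T_1}-1=\Big(\frac{\Pi_2+2+\Pi_2^{-1}}{\Lambda_2}\Big)^{\frac12}=\frac{(3+R^5)(1-8R^5)}{25R^5}.
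\]
This gives $\mathsf c_{24}=\beta_1$ and the first quadratic equation.

For distinct $i,j\notin I$, we have $\mathsf c_I\,\mathsf c_{I\cup\{i,j\}}=C_{ij}\,\mathsf c_{I\cup\{i\}}\,\mathsf c_{I\cup\{j\}}$. Each of the last four formulae is a product of two such relations. The triples $(I;i,j)$ are, in order: $(\varnothing;1,2)$ and $(\varnothing;1,3)$; $(1;2,4)$ and $(4;1,2)$; $(2;1,3)$ and $(3;1,2)$; $(12;3,4)$ and $(13;2,4)$.
\end{proof}

\end{document}
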